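\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\def\TT{\mathbb{T}}
\def\DD{\mathbb{D}}
\def\FF{\mathcal{F}}
\def\NN{\mathcal{N}}
\def\II{\mathcal{I}}
\def\Fph{\mathcal{F}_{\rm ph}}
\def\eps{\varepsilon}
\def\Proof{\noindent{\it Proof. }}
\def\QED{\hfill QED\medskip}

\title[The gap of the two-dimensional Coulomb gas]{The spectral gap of the
two-dimensional Coulomb gas in strong magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider electrons on a two-dimensional torus, in a constant magnetic field
$B$ and with unscreened Coulomb repulsion. At every integer filling factor we
prove that the ground state is simple and that the spectral gap is
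$B(1+O(B^{-1/40}))$, once $B$ exceeds a threshold which is independent of the
number of electrons. All Landau levels are kept. More generally, the gap of
any two-dimensional periodic insulator survives a weak Coulomb interaction,
although this interaction is not summable. The proof carries out a local
Feshbach reduction once for each length scale of the Coulomb potential.
\end{abstract}

\section{{\bf Introduction}}

In atomic units, $n$ spin-polarized electrons on the torus
$\TT=\mathbb{R}^2/\ell\mathbb{Z}^2$, in a perpendicular magnetic field of
constant strength $B$, have the Hamiltonian
\begin{equation}\label{HB}
H^B(n)=\sum_{j=1}^n\frac12\Big(\frac1i\nabla_j-\mathbf{A}(r_j)\Big)^2
+\sum_{j<l}v(r_j-r_l),
\end{equation}
where ${\rm curl}\,\mathbf{A}=B$, and where
\begin{equation}\label{v}
v(r)=\frac1{\ell^2}\sum_{\zeta\in\frac{2\pi}{\ell}\mathbb{Z}^2\setminus\{0\}}
\frac{2\pi}{|\zeta|}\,e^{i\zeta\cdot r}
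\end{equation}
is the periodic version of $1/|r|$ with a neutralizing background. The number
$N=B\ell^2/2\pi$ of flux quanta is an integer, and $H^B(n)$ is defined by its
quadratic form on anti-symmetric functions with magnetic periodic boundary
conditions. We write $E_0(n)\le E_1(n)\le\cdots$ for its eigenvalues, repeated
according to multiplicity, and define the {\sl neutral gap} and the
{\sl charge gap} by
$$
\Delta_{\rm n}(n):=E_1(n)-E_0(n),\qquad
\Delta_{\rm c}(n):=E_0(n+1)+E_0(n-1)-2E_0(n).
$$

Each Landau level holds $N$ electrons. If $n=\nu N$ with $\nu$ an integer and
the interaction is switched off, both gaps equal $B$. The theory of the
integer quantum Hall effect takes for granted that they stay open in the
presence of the Coulomb repulsion, however large the sample. Our first result
proves this for strong fields.

\begin{theorem}\label{FMT}
For each integer $\nu\ge1$ there are constants $B_\nu$ and $C_\nu$ such that,
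for all $B\ge B_\nu$ and all $N\ge1$, the ground state of $H^B(\nu N)$ is
simple and
\begin{equation}\label{FMTa}
B\big(1-C_\nu B^{-1/40}\big)\le\Delta_{\rm n}(\nu N)\le B,\qquad
\Delta_{\rm c}(\nu N)\ge B\big(1-C_\nu B^{-1/40}\big).
\end{equation}
\end{theorem}

\begin{remarks}{\rm
(i) The point is that $B_\nu$ and $C_\nu$ do not depend on $N$. For fixed $N$
the statement is ordinary perturbation theory.

\noindent(ii) The upper bound is Kohn's theorem \cite{Ko}. The exponent
$1/40$ is an artefact of the proof. The formal calculation in \cite{KH}
suggests a relative correction of order at most $B^{-1/2}$.}
\end{remarks}

After scaling, a large $B$ is a small coupling constant, and we shall deduce
Theorem \ref{FMT} from a result on general insulators. Let
$$
k=\frac12\Big(\frac1i\nabla-\mathbf{A}\Big)^2+\mathsf{u}
$$
act on $\mathbb{C}^{n_s}$-valued functions on $\TT$. Here
${\rm curl}\,\mathbf{A}=\beta$ is constant, possibly zero, with
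$\beta\ell^2\in2\pi\mathbb{Z}$, and $\mathsf{u}$ is a bounded Hermitian matrix
potential. We make two hypotheses.
\medskip

\noindent{\bf (P)} The operator $k$ commutes with the magnetic translations by
the vectors of a lattice $\ell'\mathbb{Z}^2\supset\ell\mathbb{Z}^2$, where
$\ell'\le\ell_0$.

\noindent{\bf (G)} The interval $(E_F-\Delta/2,E_F+\Delta/2)$ contains no
spectrum of $k$.
\medskip

Let $P$ be the spectral projection of $k$ for $(-\infty,E_F)$, let $n_0\ge1$
be its rank, and put
\begin{equation}\label{Hlambda}
H(n)=\sum_{j=1}^nk_j+\lambda\sum_{j<l}v(r_j-r_l).
\end{equation}
The gaps of $H(n)$ are defined as above. We call $n_s$, $\beta$,
$\|\mathsf{u}\|_\infty$, $\ell_0$, $E_F$ and $\Delta$ the {\sl data}.

\begin{theorem}\label{SMT}
Assume {\rm(P)} and {\rm(G)}. There are constants $\lambda_0>0$ and $C$,
depending only on the data, such that for all $\ell\ge20$ and
$0\le\lambda\le\lambda_0$,
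$$
\Delta_{\rm n}(n_0)\ge\Delta-C\lambda^{1/20}>0,\qquad
\Delta_{\rm c}(n_0)\ge\Delta-C\lambda^{1/20}.
$$
\end{theorem}

This covers band insulators without a magnetic field, and Landau levels split
by a periodic potential. It also covers electrons with spin; for the Pauli
operator it applies at every odd filling factor.

Adding a constant vector to $\mathbf{A}$ threads fluxes through the torus. If
the ground state is simple for all fluxes, it defines a line bundle whose
Chern number is the flux-averaged Hall conductance, in units of $e^2/h$
\cite{AS,NTW}. Those papers have to assume the simplicity.

\begin{corollary}\label{Hall}
For $B\ge B_\nu$ and every $N$, the ground state of $H^B(\nu N)$ is simple for
all fluxes, and the flux-averaged Hall conductance is that of $\nu$ filled
Landau levels without interaction.
\end{corollary}

For lattice fermions with short-range interactions, Hastings and Michalakis
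\cite{HM} removed the flux average, assuming a uniform gap; see also
\cite{BBDF}. For weak interactions of this kind, quantization was proved in
\cite{GMP}, and the gap itself by Hastings \cite{H}, De Roeck and Salmhofer
\cite{DS} and Koma \cite{Km}. See \cite{MMMTW} for recent work on the
interacting Hofstadter model. In the continuum, \cite{CGMT} treats weakly
interacting Landau levels in the Hartree--Fock approximation. Among the
general stability theorems we mention \cite{Y,BHM}, and the work of Lapa and
Levin \cite{LL} on summable power laws. All the many-body stability theorems
for two-dimensional systems that we know of require an interaction which is
absolutely summable at infinity. The Coulomb potential misses this by a full
power of the distance. Neutrality does not repair it directly, since the
interaction of a charge with a dipole, $|r|^{-2}$, is still not summable.

Our method resembles that of Brummelhuis and Duclos \cite{BD} for atoms
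in strong fields. They decompose the Hamiltonian into blocks with respect to
the Landau band, solve for the off-diagonal block as in Feshbach's formula,
and estimate the Coulomb terms as forms, between two inverse square roots of a
simpler operator. Their constants grow with the number of electrons. We
perform an analogous step in discs of radius $R$, and repeat it for a
growing sequence of radii, each time adding the part of $v$ whose range is
about $R$. Three facts make this converge.

First, free charges may have a Coulomb energy much larger than their kinetic
energy. This energy is positive and diagonal, so it can be put into the
operator with which the forms are compared. Second, virtual excitations are
neutral. In two dimensions the charge they give to a smoothed disc has
fluctuations which hardly grow with $R$, and what remains of the interaction
at scale $R$ has relative size about $R^{-1/2}$. Third, the {\sl mean} charge
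of such a disc is bounded, because the ground state of the Hamiltonian
truncated at the previous scale is unique, hence periodic.

Several tools are borrowed. Iterated local block diagonalization goes back to
\cite{DFFR,BHM,FP}, and relatively form bounded local perturbations to
\cite{Y}. Auxiliary fermions are used to reach a product state in \cite{H}.
We decompose $v$ in the manner of \cite{FL}, and the power counting resembles
that of the classical dipole gas \cite{GK}.

Section 2 rewrites the free electrons as a lattice system with a product
ground state, and section 3 decomposes the interaction. Section 4 contains the
local Feshbach step, and section 5 the estimate on charge fluctuations.
Sections 6 and 7 prove the results stated above, and section 8 discusses their
limits. An appendix deals with the singularity of $v$ at the origin.
\medskip

\noindent{\bf Convention on constants.} The letters $c$ and $C$ denote positive
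constants which depend only on the data and may change from line to line.
Distances are measured on $\TT$, and $\DD(z,s)$ is the closed disc of centre
$z$ and radius $s$, which may be all of $\TT$.

\section{{\bf Non-interacting electrons and the filled bands}}

Let $\Lambda\subset\TT$ be the square grid of mesh $\ell/\lfloor\ell\rfloor$.
Its points are called {\sl sites}. Put $D_x=\DD(x,2)$, and choose smooth real
$\chi_x$, supported in the interior of $D_x$, with uniformly bounded
derivatives and $\sum_x\chi_x^2=1$. We write $H^1$ for the magnetic Sobolev
space.

\begin{lemma}\label{CT}
The integral kernels of $P$ and $kP$ are bounded by $Ce^{-c|r-r'|}$, and
$\|\chi_xP1_{D_y}\|_{L^2\to H^1}\le Ce^{-c|x-y|}$. In particular
$\bar\rho:=n_0/\ell^2\le C$.
\end{lemma}

\Proof This is the argument of Combes and Thomas \cite{CT}. Let
$G=(k+\|\mathsf{u}\|_\infty+1)^{-1}$. Both operators have the form $GTG$, with
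$T$ an integral of resolvents of $k$ over a bounded contour at distance at
least $c$ from the spectrum. If $\phi$ has a small Lipschitz constant, then
$e^\phi ke^{-\phi}-k$ is a small form perturbation of $k$. Hence
$e^\phi Te^{-\phi}$ is bounded on $L^2$, and $e^\phi Ge^{-\phi}$ is bounded
from $L^2$ to $H^1$. By the diamagnetic inequality the latter is also bounded
from $L^2$ to $L^\infty$, and from $L^1$ to $L^2$. Take for $\phi$ a small
multiple of the distance to a point. \QED

The range of $P$ need not have a localized orthonormal basis, so we embed the
system in a larger one. Let $\mathfrak{k}_x=L^2(D_x;\mathbb{C}^{n_s})$, and let
$k_x$ be the Dirichlet realization of $\frac12(\frac1i\nabla-\mathbf{A})^2+1$ on
$D_x$. Let $\mathfrak{K}=\mathfrak{K}_+\oplus\mathfrak{K}_-$, where both
summands are copies of $\bigoplus_x\mathfrak{k}_x$, and let $k_0$ act as
$\bigoplus_xk_x$ on each. The map
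$$
\II f:=(\chi_xP^\perp f)_{x\in\Lambda}\oplus(\chi_xPf)_{x\in\Lambda}
$$
is an isometry into $\mathfrak{K}$. Put $\Pi=\II\II^*$, $\omega=|k-E_F|$, and
define, as a form,
$$
\tilde\omega:=\II\omega\II^*+\tfrac12\Delta\,\Pi^\perp k_0\Pi^\perp\ \ge\ \tfrac12\Delta .
$$
Both $\Pi$ and $\tilde\omega$ preserve $\mathfrak{K}_\pm$. Subscripts $xy$ will
denote blocks between two sites.

\begin{lemma}\label{omega}
We have $ck_0\le\tilde\omega\le Ck_0$ and
$\|k_x^{-1/2}\tilde\omega_{xy}k_y^{-1/2}\|\le Ce^{-c|x-y|}$.
\end{lemma}

\Proof The blocks of $\Pi$ are $\chi_x\chi_y-\chi_xP\chi_y$ and
$\chi_xP\chi_y$. Those of $\II\omega\II^*$ are $\chi_x(k-E_F)(1-P)\chi_y$ and
$-\chi_x(k-E_F)P\chi_y$. By Lemma \ref{CT}, the norms of
$k_x^{1/2}\Pi_{xy}k_y^{-1/2}$ and $k_x^{-1/2}(\II\omega\II^*)_{xy}k_y^{-1/2}$
decay exponentially. This gives the second claim, and the upper bound by
Schur's test. Lemma \ref{CT} also gives
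$\|k_0^{1/2}\II f\|\le C\|f\|_{H^1}\le C\|\omega^{1/2}f\|$. The lower bound
follows on writing $f\in\mathfrak{K}$ as $\II\II^*f+\Pi^\perp f$. \QED

Let $\FF$ be the fermionic Fock space over
$\mathfrak{K}_+\oplus\overline{\mathfrak{K}_-}$, with vacuum $\Omega$. Its two
kinds of {\sl excitations} are electrons, with annihilation operators $a$ and
charge $+1$, and holes, with annihilation operators $h$ and charge $-1$. Each
site has a number operator $\NN_x$, a charge $Q_x$ and an energy
$K_x=d\Gamma(k_x\oplus\bar k_x)$, and all of these commute. Since the $i$-th
eigenvalue of $k_x$ is at least $\max(1,ci)$,
\begin{equation}\label{NK}
|Q_x|\le\NN_x\le K_x,\qquad \NN_x^2\le CK_x .
\end{equation}
For $X\subset\TT$ we put $K_X=\sum_{x\in X\cap\Lambda}K_x$, and similarly for
$\NN_X$. We write $K=K_\TT$ and $\NN=\NN_\TT$. An operator or form is
{\sl supported in $X$} if it conserves the total charge and involves only the
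sites in $X$. Such operators are even, so they commute when their supports are
disjoint. Let $\pi_X$ be the projection onto the states without excitations in
$X$.

The free Hamiltonian is
$H_0:=d\Gamma(\tilde\omega_+\oplus\overline{\tilde\omega_-})$. By Lemma
\ref{omega},
\begin{equation}\label{H0}
cK\le H_0\le CK,\qquad H_0\ge\tfrac12\Delta\,\NN .
\end{equation}
Moreover $H_0$ is a sum of terms supported in pairs $\{x,y\}$, which conserve
$\NN$ and are bounded as forms by $Ce^{-c|x-y|}(K_x+K_y)$.

Let $\NN'$ count the excitations in the range of $\Pi^\perp$, and let
$\Fph=\ker\NN'$. Put $\Psi(f)=a(f_+)+h^*(\overline{f_-})$ for
$f\in\mathfrak{K}$. The usual particle-hole transformation identifies $\Fph$
with the physical Fock space, whose field operator becomes
$\psi(f)=\Psi(\II f)$. On $\Fph$ the total charge is $n-n_0$, and $H_0$ equals
$\sum_j(k_j-E_F)$ up to a constant.

\section{{\bf The Coulomb potential at short and long distances}}

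Fix a smooth radial $g_0\ge0$, supported in the unit disc, and normalized so
that $\int_0^\infty|\hat g_0(s\zeta)|^2ds=2\pi/|\zeta|$. For $z\in\TT$ and
$s\le\ell$, let $g_{s,z}$ be the periodization of $g_0((\cdot-z)/s)$. For
$s>\ell$, let it be this periodization minus its mean. Then
\begin{equation}\label{g}
{\rm supp}\,g_{s,z}\subset\DD(z,s),\qquad|g_{s,z}|\le C,\qquad
|\nabla g_{s,z}|\le C/s,
\end{equation}
as is seen from the Fourier series when $s>\ell$. Comparing Fourier
coefficients gives
\begin{equation}\label{FdL}
v(r-r')+\frac{\hat g_0(0)^2}{\ell}
=\int_0^\infty\frac{ds}{s^4}\int_\TT g_{s,z}(r)g_{s,z}(r')\,dz .
\end{equation}
Let $v_{\rm s}$ be the contribution of $s\le1$. It satisfies
$0\le v_{\rm s}(r)\le1/|r|$ and vanishes for $|r|\ge2$. With spin sums
understood, put
$$
V:=\frac12\iint v_{\rm s}(r-r')\,\psi^*(r)\psi^*(r')\psi(r')\psi(r)\,dr\,dr' .
$$

\begin{lemma}\label{short}
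We have $V=\sum_XV_X$, where $X$ runs over the sets of at most four sites.
The form $V_X$ is supported in $X$, changes $\NN$ by at most $4$, and satisfies
$\pm V_X\le Ce^{-c\,{\rm diam}X}(1+K_X)$.
\end{lemma}

\Proof Write $\psi(r)=\sum_x\psi_x(r)$ with
$\psi_x(r)=\chi_x(r)a_x(r)+\phi_x(r)$. Here $\phi_x(r)$ is the sum of an
electron annihilation operator and a hole creation operator at the site $x$,
both smeared with $\chi_xP(\cdot,r)$. Thus $\|\phi_x(r)\|\le Ce^{-c|r-x|}$, and
$\phi_x(r)$ anticommutes with every $a_y(r')$. Let $V_X$ collect the terms of
the resulting fourfold sum whose set of sites is $X$. By Cauchy--Schwarz it is
enough to show that, for each site $w$,
$$
\int_{D_w}dr\int dr'\,v_{\rm s}(r-r')\|\psi_x(r')\psi_y(r)\varphi\|^2
\le Ce^{-c|x-w|-c|y-w|}\langle\varphi,(1+K_x+K_y)\varphi\rangle .
$$
For the terms with at least one factor $\phi$, this follows from
$v_{\rm s}\in L^1$ and $\NN_x\le K_x$. The term $a_x(r')a_y(r)$ vanishes unless
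$x$ and $y$ are within distance $C$ of $w$. It is then bounded by a multiple of
the Coulomb repulsion of the electrons at these two sites. Regard them as
fermions in the plane with at most $2n_s$ internal states, and choose a bounded
gauge on each disc. Lemma \ref{pair} and (\ref{NK}) bound their repulsion by
$C(K_x+K_y)$. \QED

We turn to $s>1$. For $g=g_{s,z}$, let $\mathsf{g}$ be the operator on
$\mathfrak{K}$ which multiplies the component at $x$ by $g(x)$, and let
$\tilde g=\II g\II^*+\Pi^\perp\mathsf{g}\Pi^\perp$. Denote by $d\Gamma^\circ$
second quantization in the field $\Psi$, normal ordered with respect to
$\Omega$. We define
$$
Q(g):=d\Gamma^\circ(\mathsf{g})=\sum_xg(x)Q_x,\qquad
A(g):=d\Gamma^\circ(\tilde g)+{\rm tr}(gP)-\bar\rho\int g .
$$
The operator $A(g)$ commutes with $\NN'$. On $\Fph$ it is the physical charge
$\sum_jg(r_j)-\bar\rho\int g$.

\begin{lemma}\label{long}
Let $g=g_{s,z}$ with $s>1$.

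\noindent(i) If $\varphi\in\Fph$ is a normalized $n_0$-electron state whose
density is $\ell'\mathbb{Z}^2$-periodic, then
$|\langle\varphi,A(g)\varphi\rangle|\le C$.

\noindent(ii) We have $A(g)=Q(g)+c_g+\sum_{\{x,y\}}y_{xy}$ with $|c_g|\le C$.
The symmetric operator $y_{xy}$ is supported in $\{x,y\}$, changes $\NN$ by at
most $2$, has zero vacuum expectation, and satisfies
\begin{equation}\label{yxy}
\|y_{xy}(1+K_x+K_y)^{-1/2}\|\le\frac Cs\,e^{-c\varrho(x,y)},
\end{equation}
where $\varrho(x,y):=|x-y|+{\rm dist}(\{x,y\},\DD(z,s))$.
\end{lemma}

\Proof The Fourier coefficients of the density are bounded by $\bar\rho$ and
vanish off $(2\pi/\ell')\mathbb{Z}^2$. The expectation in (i) is therefore at
most $\bar\rho\sum s^2|\hat g_0(s\zeta)|\le C$, the sum being over the non-zero
points of that lattice. Taking $\varphi=\Omega$ bounds the constant
$c_g={\rm tr}(gP)-\bar\rho\int g$.

Let $y_{xy}$ be the second quantization of the blocks $xy$ and $yx$ of
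$\tilde g-\mathsf{g}$. This difference vanishes when $g$ is constant, so in the
block $xy$ we may replace $g$ by $g-g(x)$. The latter is bounded at $r$ by
$C|r-x|/s$, and vanishes if $|r-x|<{\rm dist}(x,\DD(z,s))$. By Lemma \ref{CT}
the block has norm at most $Cs^{-1}e^{-c\varrho}$. Its part between
$\mathfrak{K}_+$ and $\mathfrak{K}_-$ contains a factor $P$, and obeys the same
bound in Hilbert--Schmidt norm. Hence $y_{xy}$ is bounded by
$Cs^{-1}e^{-c\varrho}(\NN_x+\NN_y+2)$, and (\ref{NK}) applies. \QED

We now introduce the length scales. Let $\theta=1/100$, let $R_0$ be large,
and put
\begin{equation}\label{scales}
R_{j+1}=R_j^{1+\theta},\qquad t_j=R_j^\theta=\frac{R_{j+1}}{R_j},\qquad
\eps_j=R_j^{-1/4},\qquad\sigma_j=t_j^2\eps_j .
\end{equation}
{\sl From now on we assume that $0\le\lambda\le R_0^{-4}$, and that $R_0$
exceeds a constant depending only on the data.} Inequalities such as
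$C(\log R_j)^{10}\le t_{j+1}/t_j$ will be used without comment.

For an integer $J\ge0$, let $d\mu=\frac\lambda2s^{-4}\,ds\,dz$ on
$(1,R_J]\times\TT$, and define the form
\begin{equation}\label{HJ}
H_J:=H_0+\lambda V+\int A(g_{s,z})^2\,d\mu
\end{equation}
on $D(K^{1/2})$. It conserves $\NN'$ and the charge. Its restriction to $\Fph$
commutes with the translations in (P). By (\ref{FdL}), its restriction to the
$n$-electron sector of $\Fph$ differs from
\begin{equation}\label{limitJ}
H(n)+\frac{\lambda\hat g_0(0)^2}{2\ell}\,n(n-1)+c'n+c''
\end{equation}
by a bounded operator which tends to zero as $J\to\infty$, for fixed $\ell$ and
$n$. The numbers $c'$ and $c''$ do not depend on $n$.

Finally we truncate the exponential tails. Let $A^{[j]}(g)$ be $A(g)$ without
the terms $y_{xy}$ having $\varrho(x,y)>R_j$. Let $H_0^{[j]}$ and $V^{[j]}$
consist of the terms of diameter at most $R_j$, and put
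$$
H^{[j]}:=H_0^{[j]}+\lambda V^{[j]}+\int_{s\le R_j}A^{[j]}(g_{s,z})^2\,d\mu .
$$

\section{{\bf Estimates for local Feshbach steps}}

We fix $J$ in this section, and put $R_{-1}=1$. For $j\ge-1$ and $X\subset\TT$
define
$$
L_j(X):=K_X+\int_{s\le R_j,\ \DD(z,s)\subset X}Q(g_{s,z})^2\,d\mu,\qquad
M_j(X):=1+L_j(X).
$$
We write $L_j:=L_j(\TT)=:K+\mathcal{D}_j$. The operators $M_j(X)$ will be called
{\sl weights}. They commute with each other and with all $\NN_x$, and they
increase with $j$ and $X$. Note that $M_{-1}(X)=1+K_X$ and
$L_j(X)\ge\pi_X^\perp$. For a form $\Xi$ and an operator $S$ we put
$$
\|\Xi\|_M:=\|M^{-1/2}\,\Xi\,M^{-1/2}\|,\qquad|S|_M:=\|M^{1/2}SM^{-1/2}\| .
$$

Let $\Lambda_j$ be the square grid with $\lceil\ell/R_j\rceil$ points on each
side of $\TT$. The {\sl cell} of $b\in\Lambda_j$ consists of the points nearest
to $b$, and $X_b:=\DD(b,10R_j)$. A {\sl $j$-interaction} is a sum
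$\Phi=\sum_{b\in\Lambda_j}\Phi_b$ of symmetric forms, where $\Phi_b$ is
supported in $X_b$ and changes $\NN$ by at most $t_j$. Its {\sl size} is
$\max_b\|\Phi_b\|_{M_j(X_b)}$. We call it {\sl pinned} if $\Phi_b\Omega=0$ for
all $b$.

If $\Phi$ is pinned and of size $\eps$, then
$\Phi_b=\pi_{X_b}^\perp\Phi_b\pi_{X_b}^\perp$, so that
$\pm\Phi_b\le2\eps L_j(X_b)$. Since the $X_b$ have bounded overlap,
\begin{equation}\label{pinned}
\pm\Phi\le C\eps L_j .
\end{equation}
For the same reason, grouping the terms by cells makes $\Phi$ a pinned
$l$-interaction of size at most $C\eps$, for every $l>j$.

Let $p_j=\lceil C_1\log R_j\rceil$, where $C_1$ depends only on the data and is
fixed in the proof of Theorem \ref{step}. Put $m_j=(p_j+1)t_j$ and
$Z_b=\DD(b,30p_jR_j)$. Suppose that for each $b\in\Lambda_j$ we are given a
vector $\xi_b\perp\Omega$ of total charge zero such that
\begin{equation}\label{xi}
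\xi_b\mbox{ has at most $m_j$ excitations, all in }Z_b,\qquad
\|K^{1/2}\xi_b\|\le C_1\eps_j .
\end{equation}
Let $S_b=|\xi_b\rangle\langle\Omega|-|\Omega\rangle\langle\xi_b|$ on the Fock
space of $Z_b$, extended by the identity on the other sites. The unitary
$e^{S_b}$ is called a {\sl gate}. It changes $\NN$ by at most $m_j$. Each $Z_b$
meets at most $Cp_j^2$ others, so the gates can be arranged in $Cp_j^2$ layers,
with disjoint supports within each layer. The product of these layers is called
a {\sl circuit of level $j$}.

\begin{lemma}\label{gate}
If $X\supset Z_b$ and $M=M_l(X)$, with any $l\ge-1$, then
$|S_b|_M\le Cm_j\eps_j$.
\end{lemma}

\Proof Write $Z=Z_b$, and split $Q(g)=Q^{\rm in}(g)+Q^{\rm out}(g)$ according to
the sites inside and outside $Z$. Let $M^{\rm out}$ be obtained from $M$ by
omitting $K_Z$ and $Q^{\rm in}$. By (\ref{g}), $\int g_{s,z}(x)^2d\mu\le C$ for
every $x$, and therefore $\int Q^{\rm in}(g_{s,z})^2d\mu\le C\NN_Z^2$. On the
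subspace $\NN_Z\le m_j$ we obtain
$$
M\le2M^{\rm out}+K_Z+Cm_j^2,\qquad M^{\rm out}\le2M+Cm_j^2,
$$
while $M=M^{\rm out}$ on the range of $\pi_Z$. The operator $M^{\rm out}$
commutes with both terms of $S_b$. The first inequality bounds
$|\xi_b\rangle\langle\Omega|$ by $Cm_j\|K^{1/2}\xi_b\|$, and the second bounds
its adjoint by $Cm_j\|\xi_b\|$. \QED

\begin{lemma}\label{cone}
Let $u_i,\dots,u_j$ be circuits of levels $i,\dots,j$, from which some gates
may be omitted, and let $u=u_i\cdots u_j$. Let $X$ be a union of at most four
discs of radius at most $30p_iR_i$, and $X'$ the union of the concentric discs
of radius $R_{j+1}$. There is a sub-product $w$ of $u$ such that:

\noindent(i) $u^*\Xi u=w^*\Xi w$ for every $\Xi$ supported in $X$;

\noindent(ii) $w$ is supported in $X'$ and changes $\NN$ by at most $t_{j+1}/3$;

\noindent(iii) $\sum|S|_M\le2\sigma_i$, where the sum is over the gates $e^S$
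in $w$, and $M$ is either $1$ or a weight of a set containing $X'$.

In particular $|w-1|_M\le3\sigma_i$ and $|w|_M\le2$.
\end{lemma}

\Proof Conjugate one layer at a time, and discard the gates which do not meet
the current support. A layer of level $l$ increases the radii by at most
$60p_lR_l$. After level $l$ the radii are thus at most $Cp_l^3R_l\le R_{l+1}$,
and at most $Cp_l^6$ gates of that level have been kept. Together these change
$\NN$ by at most $Cp_l^6m_l$. By Lemma \ref{gate} they contribute at most
$Cp_l^6m_l\eps_l\le\sigma_l$ to the sum in (iii). Now sum over $l$. \QED

The following theorem is the local form of the Feshbach reduction.

\begin{theorem}\label{step}
Let $F$ be a pinned $j$-interaction of size at most $C_0$, such that
$c_0L_j\le F\le C_0L_j$, where $c_0$ and $C_0$ depend only on the data. Let
$\Phi$ be a $j$-interaction of size at most $\eps_j$. Then there is a circuit
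$u$ of level $j$ such that
$$
u^*(F+\Phi)u=e+F+W+\Phi' .
$$
Here $e\in\mathbb{R}$, $W$ is a pinned $(j+1)$-interaction of size at most
$R_j^{-1/5}$, and $\Phi'$ is a $(j+1)$-interaction of size at most
$\eps_{j+1}/3$.
\end{theorem}

\Proof We drop the index $j$ from $L$, $R$, $p$, $t$, $m$, $\eps$ and $\sigma$.
\medskip

\noindent{\bf The off-diagonal block.} Put
$e_b=\langle\Omega,\Phi_b\Omega\rangle$ and $f_b=(\Phi_b-e_b)\Omega$, which is
an element of the dual of the form domain. Its excitations lie in $X_b$, where
$L\ge\frac12M_j(X_b)$ on $\Omega^\perp$. Hence $\|L^{-1/2}f_b\|\le\sqrt2\,\eps$.
Feshbach's formula suggests solving $F\xi=-f_b$, and we do so approximately.
On $\Omega^\perp$ the operator $T=1-C_0^{-1}L^{-1/2}FL^{-1/2}$ satisfies
$0\le T\le1-c_0/C_0$. Define
$$
\xi_b:=-\frac1{C_0}L^{-1/2}\sum_{l=0}^{p-1}T^lL^{-1/2}f_b,\qquad
\eta_b:=F\xi_b+f_b=L^{1/2}T^pL^{-1/2}f_b .
$$
If $C_1$ is large enough in terms of $c_0$ and $C_0$, then
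\begin{equation}\label{resid}
\|L^{1/2}\xi_b\|\le C_1\eps,\qquad\|L^{-1/2}\eta_b\|\le\eps^2 .
\end{equation}
The powers of $L$ commute with all $\NN_x$. Since $F$ is pinned, only those of
its terms act on a vector which meet the region containing its excitations.
Each factor $T$ therefore enlarges that region by at most $20R$, and adds at
most $t$ excitations. It follows that $\xi_b$ satisfies (\ref{xi}), and that
$\eta_b$ also has at most $m$ excitations, all in $Z_b$. Let $u$ be the
corresponding circuit.
\medskip

\noindent{\bf The second order terms.} Apply Lemma \ref{cone} to $X_b$, with
$M=M_j(\DD(b,R_{j+1}))$. If $\sum S$ is the sum over the gates in $w$, then
$|w-1-\sum S|_M\le C\sigma^2$. Consequently
$$
\|u^*\Phi_bu-\Phi_b\|_M\le C\sigma\eps,\qquad
\Big\|u^*F_bu-F_b-\sum_{b'}[F_b,S_{b'}]\Big\|_M\le C\sigma^2 .
$$
These remainders are supported in $\DD(b,R_{j+1})$ and change $\NN$ by at most
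$t_{j+1}$. Apart from them, $u^*(F+\Phi)u$ equals $F+\sum_b\Theta_b$, where
$\Theta_b:=\Phi_b+[F,S_b]$.
\medskip

\noindent{\bf The first order terms.} At most $Cp^2$ terms of $F$ meet $Z_b$.
Thus $\Theta_b$ is supported in $Z=\DD(b,60pR)$, it changes $\NN$ by at most
$t+m$, and $\|\Theta_b\|_{M_j(Z)}\le\sigma$ by Lemma \ref{gate}. Since
$F\Omega=0$ and $S_b\Omega=\xi_b$, we have $\Theta_b\Omega=e_b\Omega+\eta_b$.
On the Fock space of $Z$ this means that
$$
\Theta_b=e_b+\pi_Z^\perp(\Theta_b-e_b)\pi_Z^\perp
+\big(|\eta_b\rangle\langle\Omega|+|\Omega\rangle\langle\eta_b|\big).
$$
On vectors whose excitations lie in $Z_b$ we have $L=L_j(Z)$. So by
(\ref{resid}) the last bracket has norm at most $2\eps^2$ relative to $M_j(Z)$.
\medskip

A cell of $\Lambda_{j+1}$ contains at most $Ct^2$ points of $\Lambda_j$, and we
group the terms accordingly. The terms $\pi_Z^\perp(\Theta_b-e_b)\pi_Z^\perp$
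form $W$, whose size is at most $Ct^2\sigma=CR^{-0.21}$. The brackets and the
second order remainders form $\Phi'$, whose size is at most
$Ct^2\sigma^2=CR^{-0.44}$. Since $\eps_{j+1}=R^{-0.2525}$, the theorem follows.
\QED

\section{{\bf Effective charges at large distances}}

We have to know what the circuits already constructed do to $A(g)$. The triangle
inequality is not good enough here, since it turns $s^2$ terms of size $1/s$
into a bound of order $s$. The next lemma replaces it.

\begin{lemma}\label{CLT}
Let $Y_1,\dots,Y_n$ be supported in disjoint sets $X_1,\dots,X_n\subset X$.
Assume that $\langle\Omega,Y_i\Omega\rangle=0$ and
$\|Y_i(1+K_{X_i})^{-1/2}\|\le\alpha$. Then
$$
\Big\|\sum_iY_i\,(1+K_X)^{-1/2}\Big\|\le3\alpha\sqrt n .
$$
\end{lemma}

\Proof Write $Y_i=Y_i\pi_{X_i}^\perp+T_i$. Then $T_i=\pi_{X_i}^\perp
Y_i\pi_{X_i}$ and $\|T_i\|\le\alpha$. We have
$$
\|Y_i\pi_{X_i}^\perp\varphi\|\le\sqrt2\,\alpha\|K_{X_i}^{1/2}\varphi\|,\qquad
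\|T_i^*\varphi\|\le\alpha\|K_{X_i}^{1/2}\varphi\| ,
$$
and $\sum_i\|K_{X_i}^{1/2}\varphi\|\le\sqrt n\,\|K_X^{1/2}\varphi\|$. For $i\ne l$
the operators $T_i^*$ and $T_l$ commute, so that
$$
\Big\|\sum_iT_i\varphi\Big\|^2\le\sum_i\|T_i\varphi\|^2
+\Big(\sum_i\|T_i^*\varphi\|\Big)^2
\le n\alpha^2\|(1+K_X)^{1/2}\varphi\|^2 .
$$
Adding the two contributions gives the lemma. \QED

\begin{lemma}\label{charge}
Let $u_0,\dots,u_j$ be circuits of levels $0,\dots,j$, and put
$U_i=u_0\cdots u_{i-1}$, $U_0=1$. Let $g=g_{s,z}$ with $R_j<s\le R_{j+1}$. Then
$$
U_{j+1}^*A^{[j+1]}(g)U_{j+1}=Q(g)+\gamma+Y,
$$
where $\gamma\in\mathbb{R}$, $Y$ is supported in $X=\DD(z,6R_{j+1})$, and
\begin{equation}\label{Ybound}
\|Y(1+K_X)^{-1/2}\|\le CR_0t_j^2 .
\end{equation}
\end{lemma}

\Proof We show by induction on $i=0,\dots,j+1$ that
$$
U_i^*A^{[i]}(g)U_i=Q(g)+\gamma_i+\sum_{b\in\Lambda_i}Y_{i,b} .
$$
Here the symmetric operator $Y_{i,b}$ is supported in $\DD(b,3R_i)$, has zero
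vacuum expectation, vanishes unless $|b-z|\le s+2R_i$, and satisfies
\begin{equation}\label{alpha}
\|Y_{i,b}(1+K_{\DD(b,3R_i)})^{-1/2}\|\le\alpha_iR_i/s,\qquad
\alpha_i:=R_0C_2^{\,i+1},
\end{equation}
with a constant $C_2\ge1$. For $i=0$ we group the $y_{xy}$ by the cell
containing $x$, and add the bounds (\ref{yxy}). This gives $CR_0^2/s$.

To pass from $i$ to $i+1$, we conjugate by $u_i$ and add
$U_{i+1}^*(A^{[i+1]}-A^{[i]})U_{i+1}$. Four kinds of terms arise. We estimate
their sums over one cell of $\Lambda_{i+1}$, in the norm of (\ref{alpha}) for
$i+1$.
\medskip

\noindent{\bf The old terms $Y_{i,b}$.} There are at most $Ct_i^2$ of them, and
they split into $C$ families with disjoint supports. Lemma \ref{CLT} bounds
their sum by $Ct_i\alpha_iR_i/s=C\alpha_iR_{i+1}/s$.
\medskip

\noindent{\bf The differences $u_i^*Y_{i,b}u_i-Y_{i,b}$.} By Lemma \ref{cone},
each one equals $w^*Y_{i,b}(w-1)+(w^*-1)Y_{i,b}$. It is supported in
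$\DD(b,R_{i+1})$ and has norm at most $C\sigma_i\alpha_iR_i/s$. Their sum is at
most $Ct_i^2\sigma_i\alpha_iR_i/s\le\alpha_iR_{i+1}/s$.
\medskip

\noindent{\bf The difference $u_i^*Q(g)u_i-Q(g)$.} This is a telescoping sum
over the gates. Its terms are the operators $e^{-S_b}Q(g)e^{S_b}-Q(g)$,
conjugated by the later gates of $u_i$. Such a term is supported in
$\DD(b,R_{i+1})$, vanishes unless $Z_b$ meets $\DD(z,s)$, and has operator norm
at most $\|[Q(g),S_b]\|=\|Q(g)\xi_b\|$. Since $\xi_b$ is neutral, we may replace
$g$ by $g-g(b)$ here. By (\ref{g}) and (\ref{xi}),
$$
\|Q(g)\xi_b\|\le Cm_i\,\frac{p_iR_i}{s}\,\eps_i\le\sigma_i\frac{R_i}s .
$$
The sum over a cell is at most $R_{i+1}/s$.
\medskip

\noindent{\bf The tails $U_{i+1}^*y_{xy}U_{i+1}$, for
$R_i<\varrho(x,y)\le R_{i+1}$.} By Lemma \ref{cone} and (\ref{yxy}), each is
supported in $\DD(x,2R_{i+1})$ and has norm at most $Ce^{-cR_i}/s$. At most
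$CR_{i+1}^4$ of them have $x$ in a given cell, so their sum is at most
$R_{i+1}/s$.
\medskip

We move the vacuum expectation of each cell sum into $\gamma_{i+1}$, which at
most doubles its norm. This proves (\ref{alpha}) for $i+1$, if $C_2$ is large,
and the support conditions are clear from the above.

For $i=j+1$ at most $C$ terms are non-zero, and all are supported in $X$. Since
$C_2^{\,j+2}\le t_j$ and $R_{j+1}/s\le t_j$, we obtain (\ref{Ybound}). \QED

The lemma says nothing about $\gamma$. For arbitrary circuits $\gamma$ could be
of order $s$, and it will be bounded in the next section by means of (P).

\section{{\bf Proof of Theorem \ref{SMT}}}

We first prove a normal form for the truncated Hamiltonians (\ref{HJ}).

\begin{theorem}\label{NF}
For every $J\ge0$ there are circuits $u_0,u_1,\dots$ of levels $0,1,\dots$,
whose product converges to a unitary $U$, and a real number $e$, such that
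\begin{equation}\label{NF1}
U^*H_JU=e+F,\qquad F\Omega=0,\qquad F\ge(1-CR_0^{-1/5})H_0 .
\end{equation}
Moreover $U\Omega\in\Fph$, and
\begin{equation}\label{NF2}
|\langle U\Omega,A(g_{s,z})U\Omega\rangle|\le C\qquad
\mbox{for all $s>1$ and $z\in\TT$.}
\end{equation}
\end{theorem}

\Proof We argue by induction on $J$, and assume the theorem for all smaller
values. With $U_j=u_0\cdots u_{j-1}$, we construct the circuits so that for all
$j\ge0$
\begin{equation}\label{Ij}
U_j^*H^{[j]}U_j=e_j+F_j+\Phi_j,\qquad
F_j=H_0^{[0]}+\mathcal{D}_j+\sum_{i=1}^jW_i .
\end{equation}
Here $W_i$ is a pinned $i$-interaction of size at most $R_{i-1}^{-1/5}$, and
$\Phi_j$ is a $j$-interaction of size at most $\eps_j$.

The choices are made by a fixed rule, and for $j\le J$ neither $H^{[j]}$ nor the
weights $M_j(X)$ depend on $J$. Hence {\sl $u_0,\dots,u_j$ are the same for all
$J\ge j$}.
\medskip

\noindent{\bf The first scale.} We have
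$$
\Phi_0=\lambda V^{[0]}+\int_{s\le R_0}\big(A^{[0]}(g_{s,z})^2-Q(g_{s,z})^2\big)d\mu .
$$
By (\ref{NK}) and Lemma \ref{long}, the integrand is bounded by
$Cs^4(1+K_{\DD(z,2R_0)})$. With Lemma \ref{short}, this shows that $\Phi_0$ has
size at most $C\lambda R_0^3\le\eps_0$.
\medskip

\noindent{\bf The Feshbach step.} Assume (\ref{Ij}) for $j$. We have
$\pm(H_0-H_0^{[0]})\le Ce^{-cR_0}K$, so that (\ref{pinned}) gives
\begin{equation}\label{FH0}
\pm(F_j-H_0-\mathcal{D}_j)\le CR_0^{-1/5}L_j .
\end{equation}
By (\ref{H0}) it follows that $c_0L_j\le F_j\le C_0L_j$. After grouping by
cells, $F_j$ is a pinned $j$-interaction of size at most $C_0$. The constants
$c_0,C_0$ can be fixed once and for all from the bounds on $H_0$. Theorem
\ref{step} now provides $u_j$, $W_{j+1}$ and a remainder of size at most
$\eps_{j+1}/3$. It remains to show that
\begin{equation}\label{new}
U_{j+1}^*\big(H^{[j+1]}-H^{[j]}\big)U_{j+1}-(\mathcal{D}_{j+1}-\mathcal{D}_j)
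\end{equation}
is a $(j+1)$-interaction of size at most $2\eps_{j+1}/3$.

Now $H^{[j+1]}-H^{[j]}$ is built from terms supported on at most four sites,
which change $\NN$ by at most $4$. By Lemma \ref{cone} their conjugates change
$\NN$ by at most $t_{j+1}$. We assign each term to the cell containing $z$, or,
for $H_0$ and $V$, to the cell containing one of its sites. Its conjugate is
then supported in the corresponding $X_b$. Only the size remains to be
estimated.
\medskip

\noindent{\bf Bound on the tails.} These are the terms of $H_0+\lambda V$ with
diameter in $(R_j,R_{j+1}]$, together with
$\int_{s\le R_j}((A^{[j+1]})^2-(A^{[j]})^2)d\mu$. Each of their terms is
supported on a set $X$ of at most four sites and is bounded by
$Ce^{-cR_j}(1+K_X)$. By Lemma \ref{cone}, conjugation costs at most a factor $4$
if $1+K_X$ is replaced by $1+K_{X_b}$. The number of terms per cell is bounded
by a power of $R_{j+1}$, and the $\mu$-measure of a cell by $R_{j+1}^2$. The
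size of the tails is therefore at most $\eps_{j+1}/3$.

If $j\ge J$ there is nothing else in (\ref{new}). So let $j<J$, let
$R_j<s\le R_{j+1}$, and take $g$, $\gamma$, $Y$ and $X$ as in Lemma \ref{charge}.
\medskip

\noindent{\bf Bound on $\gamma$.} By induction the theorem holds for $H_j$. Its
circuits are $u_0,\dots,u_j$, followed by some $u'_{j+1},u'_{j+2},\dots$. Its
ground state is thus $\varphi=U_{j+1}U'\Omega$, with
$U'=u'_{j+1}u'_{j+2}\cdots$. Then
\begin{equation}\label{mean}
\gamma=\langle\varphi,A(g)\varphi\rangle
-\langle\varphi,(A(g)-A^{[j+1]}(g))\varphi\rangle
-\langle U'\Omega,(Q(g)+Y)U'\Omega\rangle .
\end{equation}
The first term is bounded by (\ref{NF2}). Lemma \ref{cone}, with $M=1+K$, gives
$\langle\varphi,K_x\varphi\rangle\le4$ for every site $x$. By (\ref{yxy}) the
second term is therefore at most $Cse^{-cR_{j+1}}\le C$. In the third term
$Q(g)+Y$ is supported in $X$. By Lemma \ref{cone} we may replace $U'$ by a
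unitary $w$ with $\|(1+K)^{1/2}w\Omega\|\le2$. Using $\pm Q(g)\le CK$ and
(\ref{Ybound}), we conclude that $|\gamma|\le CR_0t_j^2$. Hence
\begin{equation}\label{gY}
\|(\gamma+Y)(1+K_X)^{-1/2}\|\le CR_0t_j^2 .
\end{equation}

\noindent{\bf Bound on the new shell.} For $b\in\Lambda_{j+1}$, let $\Gamma_b$
be the set of $(s,z)$ with $R_j<s\le R_{j+1}$ and $z$ in the cell of $b$. Then
$\mu(\Gamma_b)\le\lambda R_{j+1}^2R_j^{-3}=\lambda t_j^2/R_j$. The remaining
part of (\ref{new}) attached to $b$ is the form
$$
\int_{\Gamma_b}\Big(2\,{\rm Re}\,\langle Q(g)\varphi,(\gamma+Y)\varphi\rangle
+\|(\gamma+Y)\varphi\|^2\Big)\,d\mu ,
$$
where now $\varphi$ is any vector in the form domain. Put $M=M_{j+1}(X_b)$. By
the definition of the weights, and by (\ref{gY}),
$$
\int_{\Gamma_b}\|Q(g)\varphi\|^2d\mu\le\|M^{1/2}\varphi\|^2,\qquad
\int_{\Gamma_b}\|(\gamma+Y)\varphi\|^2d\mu\le\kappa^2\|M^{1/2}\varphi\|^2,
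$$
where $\kappa^2=C\lambda R_0^2t_j^6/R_j\le R_j^{-0.94}$. By Cauchy--Schwarz the
size of the shell is at most $2\kappa+\kappa^2\le\eps_{j+1}/3$. This proves
(\ref{Ij}) for $j+1$.
\medskip

\noindent{\bf The limit $j\to\infty$.} Once $R_j\ge\ell$, each circuit consists
of one gate. By Lemma \ref{gate}, the $U_j$ and their inverses converge in norm,
both on $\FF$ and on $D(K^{1/2})$. By (\ref{NK}), all weights are bounded by an
$\ell$-dependent multiple of $1+K$. Therefore $H^{[j]}\to H_J$, $\Phi_j\to0$ and
$F_j\to F$ as bounded forms on $D(K^{1/2})$. Now (\ref{NF1}) follows from
(\ref{FH0}), (\ref{H0}) and $\mathcal{D}_j\ge0$. In particular the form $H_J$
is closed, and its ground state $U\Omega$ is simple and isolated.
\medskip

\noindent{\bf The ground state is physical.} All of this holds for every
$\lambda\in[0,R_0^{-4}]$. The form $H_J$ is affine in $\lambda$, with a fixed
domain, so its ground state projection is continuous in $\lambda$. The ground
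state is an eigenvector of $\NN'$. The eigenvalue is an integer which vanishes
for $\lambda=0$, so it vanishes throughout. Thus $U\Omega\in\Fph$, and it has
$n_0$ electrons because the gates conserve the charge. Being simple, it is
invariant up to a phase under the translations in (P). Its density is then
periodic, and Lemma \ref{long}(i) gives (\ref{NF2}). \QED

\noindent{\it Proof of Theorem \ref{SMT}.} Let $\lambda>0$ be small, take
$R_0=\lambda^{-1/4}$, and put $\delta=CR_0^{-1/5}=C\lambda^{1/20}$. A neutral
vector orthogonal to $\Omega$ has at least two excitations, and a vector of
charge $\pm1$ has at least one. By (\ref{NF1}) and (\ref{H0}), the spectrum of
$H_J$ in the neutral sector consists of the simple eigenvalue $e$ and a subset
of $[e+(1-\delta)\Delta,\infty)$. In the sectors of charge $\pm1$ it lies above
$e+(1-\delta)\Delta/2$.

The subspace $\Fph$ reduces $H_J$ and contains its ground state, so the same
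statements hold for the restriction to $\Fph$. Let $J\to\infty$ with $\ell$
fixed, and use (\ref{limitJ}). We obtain
$$
\Delta_{\rm n}(n_0)\ge(1-\delta)\Delta,\qquad
\Delta_{\rm c}(n_0)\ge(1-\delta)\Delta-\lambda\hat g_0(0)^2/\ell .
$$
This proves the theorem. \QED

\section{{\bf Proof of Theorem \ref{FMT} and Corollary \ref{Hall}}}

The dilation $r\to r/\sqrt B$ transforms $H^B(n)$ into $B$ times the operator
(\ref{Hlambda}), with
$$
n_s=1,\qquad\beta=1,\qquad\mathsf{u}=0,\qquad\ell=\sqrt{2\pi N},\qquad
\lambda=B^{-1/2}.
$$
The eigenvalues of $k$ are $\frac12,\frac32,\dots$, each of multiplicity $N$. So
(G) holds with $E_F=\nu$ and $\Delta=1$, and $n_0=\nu N$. The magnetic
translations by $(\ell/N)\mathbb{Z}^2$ preserve the boundary conditions and
commute with $k$. So (P) holds with $\ell_0=\sqrt{2\pi}$. For $N\ge64$ we have
$\ell\ge20$, and Theorem \ref{SMT} gives the lower bounds in (\ref{FMTa}). For
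the finitely many remaining $N$ they follow from the min-max principle, since
the interaction is form bounded relative to the kinetic energy.

For the upper bound we recall the argument of \cite{Ko}. The two components of
the total kinetic momentum $\sum_j(\frac1i\nabla_j-\mathbf{A}(r_j))$ form a
canonical pair, up to a factor, and commute with the interaction. Hence $H^B(n)$
is the sum of a harmonic oscillator of frequency $B$ and of an operator acting
on a different tensor factor. It follows that $E_0(n)+B$ is an eigenvalue.

Adding a constant vector to $\mathbf{A}$ changes neither the data nor the
validity of (P) and (G). The ground state of (\ref{Hlambda}) is therefore
simple for all fluxes and all $\lambda\in[0,B_\nu^{-1/2}]$, and its projection
depends continuously on these parameters. The Chern number is a homotopy
invariant, so it equals its value at $\lambda=0$. \QED

\section{{\bf Concluding remarks}}

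The dimension enters through Lemma \ref{charge}. In dimension $d$ the
fluctuations of a smooth charge at scale $R$ are of order $R^{(d-2)/2}$, and the
Coulomb energy they carry is of order $R^{d-3}$. For $d=2$ this leaves a power
of $R$ to spare, which pays for all the losses in section 4. For $d=3$ nothing
is left. One would have to follow the dielectric constant from scale to scale,
and we make no claim about that case.

Hypothesis (P) is used only to bound the mean charge in (\ref{mean}), and we
expect that some such hypothesis is necessary. Heuristically, a bounded
polarization pointing away from one point carries a charge density of order
$1/|r|$. Its potential at that point grows like $\lambda\log\ell$, which would
eventually close the gap. Extending Theorem \ref{SMT} to weak random potentials
therefore needs a further idea.

Corollary \ref{Hall} concerns the flux-averaged conductance, and we have not
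attempted to remove the average as in \cite{HM}. Fractional fillings are outside
the scope of the method, which starts from a simple, gapped ground state of the
non-interacting system.

\appendix
\section{{\bf A bound on the Coulomb repulsion of fermions in the plane}}

The proof below uses the local exclusion principle of Dyson and Lenard \cite{DL}.

\begin{lemma}\label{pair}
Let $\varphi$ be a normalized anti-symmetric function of $n$ variables in
$\mathbb{R}^2\times\{1,\dots,q\}$, and let $T=\sum_i\|\nabla_i\varphi\|^2$. Then
$$
\Big\langle\varphi,\sum_{i<l}|r_i-r_l|^{-1}\varphi\Big\rangle\le C_q\,n\sqrt T .
$$
\end{lemma}

\Proof Constants may depend on $q$. Let $\mathcal{P}(R)$ be the expected number
of pairs at distance less than $R$. The left hand side equals
$\int_0^\infty\mathcal{P}(R)R^{-2}dR$.

Every such pair lies in one square of one of four shifted grids of mesh $2R$. A
square containing $m$ particles contains at most $(m-q)_+^2+q^21_{m\ge2}$ pairs.
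The sum of the lowest $m$ Neumann eigenvalues of the square, each repeated $q$
times, is at least $cR^{-2}(m-q)_+^2$. By Neumann bracketing,
$$
\mathcal{P}(R)\le CR^2T+C\sum_i{\rm Prob}\Big(\min_{l\ne i}|r_i-r_l|\le3R\Big).
$$
When the other particles are fixed, the last event confines $r_i$ to a set $E$
of area at most $CnR^2$. The H\"older and Gagliardo--Nirenberg inequalities give
$$
\int_E|f|^2\le|E|^{3/4}\|f\|_8^2\le C|E|^{3/4}\|\nabla f\|_2^{3/2}\|f\|_2^{1/2} .
$$
We integrate over the other particles and use $\|\nabla_i\varphi\|^2=T/n$. This
bounds each probability by $C(R^2T)^{3/4}$. Since also $\mathcal{P}(R)\le n^2$,
$$
\mathcal{P}(R)\le C\min(R^2T,n^2)+Cn\min\big((R^2T)^{3/4},1\big).
$$
The integral of each term against $R^{-2}dR$ is at most $Cn\sqrt T$. \QED\end{document}
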